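\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\fy}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\dr}{\,d^{\times}\!r}
\newcommand{\ds}{\,d^{\times}\!s}
\newcommand{\tm}{\widetilde m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\avg}{avg}

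\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[NLS above the ground state without symmetry]{Global dynamics above the ground state energy for the intercritical NLS equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all $H^1$ solutions of the focusing nonlinear Schr\"odinger equation whose energy exceeds that of the ground state by at most a small amount. The result holds in every dimension and for every mass-supercritical, energy-subcritical power, with no symmetry or decay assumption. In each time direction the solution scatters, blows up in finite time, or is trapped by the ground states, and all nine combinations occur. Nakanishi and Schlag proved this for radial solutions of the cubic equation in three dimensions. The main ingredient is a bounded virial multiplier which adapts to the mass distribution at all scales. It gives a nonradial one-pass theorem. It also gives finite time blowup for negative energy, and on the unstable side below the ground state, in the whole range $0<s_c<1$. For general $H^1$ data this was known only when $s_c\le1/2$.
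\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The focusing NLS equation
\begin{equation}\label{NLS}
i\p_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,\qquad 0<s_c:=\frac d2-\frac2{p-1}<1,
\end{equation}
is locally well-posed in $H^1$ for every $d\ge1$, see Cazenave \cite{Caz}. The mass and the energy
\[
M(u)=\frac12\|u\|_2^2,\qquad E(u)=\frac12\|\na u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}
\]
are conserved. If the forward lifespan $T_+$ is finite, then $\|\na u(t)\|_2\to\I$ as $t\to T_+$. We say that $u$ scatters forward if $T_+=\I$ and $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\I$. The ground state $Q$ is the positive radial solution of $-\Delta Q+Q=Q^p$. It generates the orbit
\[
\cS:=\{e^{i\theta}Q(\cdot-y)\mid\theta\in\R,\ y\in\R^d\},\qquad d_Q(u):=\operatorname{dist}_{H^1}(u,\cS).
\]

Normalize $M(u)=M(Q)$ by scaling. For $E(u)<E(Q)$ the dynamics is decided by the sign of
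\[
K(u)=\|\na u\|_2^2-\frac{d(p-1)}{2(p+1)}\|u\|_{p+1}^{p+1}.
\]
Solutions with $K>0$ scatter, see Holmer, Roudenko \cite{HR1}, Duyckaerts, Holmer, Roudenko \cite{DHR}, Fang, Xie, Cazenave \cite{FXC}, and Akahori, Nawa \cite{AN}. The level $E(u)=E(Q)$ was studied by Duyckaerts, Roudenko \cite{DR1} and Campos, Farah, Roudenko \cite{CFR}. Nakanishi and Schlag \cite{NS} went slightly above it for radial solutions with $d=p=3$, and found nine types of behavior. Their key step, the one-pass theorem, rests on the radial Sobolev inequality. The later NLS results \cite{NR,AIKN} are radial as well, whereas for the Klein--Gordon equation finite propagation speed allows one to drop the symmetry \cite{NS2}.

The difficulty lies in the region $K<0$. The classical blowup proofs need finite variance (Glassey \cite{Gl}) or symmetry (Ogawa, Tsutsumi \cite{OT}). For general data it was long known only that the $H^1$ norm is unbounded in finite or infinite time \cite{HR2,AN,DWZ}. Very recently Yang \cite{Y} proved finite time blowup below the ground state for $d=p=3$, as conjectured in \cite{HR2}. Liu and Yang \cite{LY} extended this to $d\ge2$, $0<s_c\le1/2$. Their multiplier is built from the one-dimensional marginals of $|u|^2$, and the underlying estimate fails for $s_c>1/2$ \cite[Remark 3.3]{LY}.

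In this paper we treat all $d$ and all $0<s_c<1$, up to and above the ground state energy. Let
\[
\HH^\e:=\{u\in H^1(\R^d)\mid M(u)=M(Q),\ E(u)<E(Q)+\e^2\}.
\]

\begin{thm}\label{thm:main}
Let $d\ge1$ and $0<s_c<1$. There are $\e_*,C>0$ such that for $0<\e\le\e_*$ every solution of \eqref{NLS} with data in $\HH^\e$ belongs to exactly one of the following classes, and none of them is empty:
\begin{enumerate}
\item it scatters in both time directions;
\item it blows up in finite time in both directions;
\item it scatters forward and blows up in finite negative time;
\item it blows up in finite positive time and scatters backward;
\item it is trapped forward and scatters backward;
\item it scatters forward and is trapped backward;
\item it is trapped forward and blows up in finite negative time;
\item it blows up in finite positive time and is trapped backward;
\item it is trapped in both directions.
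\end{enumerate}
Here trapped forward means that $T_+=\I$ and $d_Q(u(t))\le C\e$ for all large $t$, and similarly backward. The sets (1), (3), (4) are open in $\HH^\e$, and (2) has nonempty interior. The set of forward scattering data in $H^1$ is open, pathwise connected and unbounded.
\end{thm}

By scaling and Galilean invariance, the classification covers all nonzero data with
\[
M(u)^{\frac{1-s_c}{s_c}}\Big(E(u)-\frac{|\Im\int\bar u\na u|^2}{4M(u)}\Big)<M(Q)^{\frac{1-s_c}{s_c}}\big(E(Q)+\e^2\big).
\]
In particular, no solution in this region grows up in infinite time. The proof uses the following criterion, which is valid at every energy.

\begin{thm}\label{thm:blow}
Let $d\ge1$ and $0<s_c<1$. If an $H^1$ solution of \eqref{NLS} satisfies $\sup_{0\le t<T_+}K(u(t))<0$, then $T_+<\I$. In particular, $u$ blows up in finite time in both directions if $E(u)<0$, or if $M(u)=M(Q)$, $E(u)<E(Q)$ and $K(u(0))<0$.
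\end{thm}

For $d\ge2$ and $s_c\le1/2$ this is essentially the result of \cite{Y,LY}. The range $1/2<s_c<1$, which includes $3<p<5$ in three dimensions, requires a different idea. Put $\be:=2s_c$, so that
\[
d-\be=\frac4{p-1}.
\]
A nonlinear bump of width $r$ has mass about $r^\be$. For $\be>1$ it cannot be seen in a one-dimensional marginal. Consider instead the field $b=(x/|x|^\be)*|u|^2$, which is of interaction Morawetz type \cite{CKSTT,PV}. Its divergence is at least $d-\be$ times the largest eigenvalue of $\na b$. This is exactly the ratio for which the virial derivative is bounded by the energy, provided that $\na b$ is normalized to unit size wherever $u$ concentrates.

We achieve this normalization by splitting $b$ into scales and switching the scales off, from large to small, with a weight that depends on $x$. Switching off produces a gain, whose relative size may be as small as $1/\log\|\na u\|_2$. The weight is designed so that every error is absorbed at the point where it occurs, either by this gain or by the unused part of the kinetic energy. A logarithmic gain is enough for a Riccati argument.

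Two statements of \cite{NS} are not extended here. First, \cite{NS} asserts that (2) is open in the radial class. We prove openness of (2) only at solutions which come close to $\cS$, since only for those do we know the sign of the virial before blowup. Second, we do not describe the asymptotics of trapped solutions for general $(d,p)$. For $d=p=3$, Beceanu \cite[Theorem 1.1]{Bec} showed that solutions staying $\dot H^{1/2}$-close to a ground state orbit lie on an analytic manifold of codimension one, and split in $\dot H^{1/2}$ into a moving soliton, a free wave and a vanishing error. This applies to the trapped solutions of Theorem~\ref{thm:main}.

Sections \ref{sec:ground} and \ref{sec:mod} describe the dynamics near $\cS$, along the lines of \cite{NS,DR1}. Section \ref{sec:onepass} states the virial estimate and derives from it Theorem \ref{thm:blow} and the blowup half of the one-pass theorem. The scattering half is in Section \ref{sec:scat}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:mult} constructs the new multiplier for $s_c\ge1/2$. For $s_c<1/2$ we use the multiplier of \cite{Y,LY}, see Appendix \ref{app}.

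\section{The ground state and its linearization}\label{sec:ground}

The function $Q$ is smooth, decays exponentially, and satisfies $|\na Q|\lec Q$ and $K(Q)=0$. It is the optimizer, unique up to symmetries, of the Gagliardo--Nirenberg inequality, and optimizing sequences are compact up to symmetries \cite{W1,Kw,Li}. Thus
\begin{equation}\label{GN}
M(u)=M(Q)\implies\frac{\|u\|_{p+1}^{p+1}}{\|Q\|_{p+1}^{p+1}}\le\Big(\frac{\|\na u\|_2}{\|\na Q\|_2}\Big)^{d(p-1)/2}.
\end{equation}
We distinguish the two sides of $\cS$ by the sign of
\[
\Theta(u):=\|u\|_{p+1}^{p+1}-\|Q\|_{p+1}^{p+1}.
\]
With $c_K=s_c(p-1)/(p+1)>0$ one has
\begin{equation}\label{K}
K(u)=2E(u)-c_K\|u\|_{p+1}^{p+1}=2(E(u)-E(Q))-c_K\Theta(u).
\end{equation}

Let $L_+=-\Delta+1-pQ^{p-1}$, $L_-=-\Delta+1-Q^{p-1}$ and $Q'=\frac2{p-1}Q+x\cdot\na Q$. We write $\LR{\cdot|\cdot}$ for the real $L^2$ pairing. The following facts can be found in \cite{W2,Kw} and \cite[Section 3]{CFR}. The operator $L_-$ is nonnegative with kernel $\R Q$. The operator $L_+$ has exactly one negative eigenvalue, and its kernel is spanned by the $\p_kQ$. Moreover
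\[
L_+Q=-(p-1)Q^p,\qquad L_+Q'=-2Q,\qquad\LR{Q|Q'}\ne0,
\]
and there are $\mu>0$ and real radial Schwartz functions $\fy,\psi$ with
\[
L_+\fy=-\mu\psi,\qquad L_-\psi=\mu\fy,\qquad\LR{\fy|\psi}=1.
\]
It follows that $\LR{\fy|Q}=\LR{\psi|Q'}=0$. The form of $L_+$ is negative on both $Q$ and $\fy$, but on no plane. Hence $\LR{L_+Q|\fy}\ne0$, and we choose the sign of $(\fy,\psi)$ to make this number negative. Then $Z_s:=(1-s)Q+s\fy$ satisfies $\LR{L_+Z_s|Z_s}<0$ for $0\le s\le1$.

\begin{lem}\label{lem:coer}
For real $w_1\perp\na Q$ and $w_2\perp Q'$, uniformly in $s\in[0,1]$,
\[
\|w_1\|_{H^1}^2+\|w_2\|_{H^1}^2\lec\LR{L_+w_1|w_1}+\LR{L_-w_2|w_2}+C\LR{L_+Z_s|w_1}^2.
\]
\end{lem}

\begin{proof}
Since $L_+$ has one negative direction, its form is nonnegative on $\{L_+Z_s\}^\perp$ and vanishes there only on $\ker L_+$. As $L_+$ is a compact perturbation of $1-\Delta$, the form is coercive on $\{L_+Z_s,\na Q\}^\perp$. Subtract from $w_1$ the multiple of $Z_s$ that puts it in this space. Similarly, $L_-$ is coercive on $\{Q'\}^\perp$ because $\LR{Q|Q'}\ne0$.
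\end{proof}

We quote three results from scattering theory.

\begin{thm}\label{thm:cite}
Let $d\ge1$ and $0<s_c<1$.
\begin{enumerate}
\item[(a)] \cite[Section 4]{FXC} There is $q_0<\I$ such that $\|e^{it\Delta}u_0\|_{L^{q_0}((0,\I);L^{p+1})}\lec\|u_0\|_{H^1}$, and the solution with data $u_0\in H^1$ scatters forward if the left-hand side is small enough.
\item[(b)] \cite[Section 3]{DR2} If $M(u)=M(Q)$, $T_+=\I$ and $\limsup_{t\to\I}\Theta(u(t))<0$, then $u$ scatters forward.
\item[(c)] \cite[Theorems 1.1, 1.2]{CFR} If $M(u)=M(Q)$, $E(u)=E(Q)$ and $\|\na u(0)\|_2<\|\na Q\|_2$, then $u$ is global and scatters in at least one time direction.
\end{enumerate}
\end{thm}

If $u$ scatters forward, then the norm in (a) of $e^{it\Delta}u(T)$ tends to $0$ as $T\to\I$. Hence the set of forward scattering data is open in $H^1$. It is also pathwise connected: follow $u$ up to a large time $T$, and then the segment from $u(T)$ to $0$.

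\section{Modulation and hyperbolic dynamics}\label{sec:mod}

If $d_Q(u)$ is small, the implicit function theorem gives
\[
u=e^{i\theta}(Q+w)(\cdot-y),\quad w=w_1+iw_2,\quad w_1\perp\na Q,\quad w_2\perp Q',\quad\|w\|_{H^1}\simeq d_Q(u).
\]
Define
\[
\la_1=\LR{w_1|\psi},\qquad\la_2=\LR{w_2|\fy},\qquad\la_\pm=\la_1\pm\la_2,\qquad|\la|=|\la_+|+|\la_-|.
\]
Along a solution the parameters are $C^1$, and
\[
\p_tw=L_-w_2-iL_+w_1-i(\dot\theta-1)(Q+w)+\dot y\cdot\na(Q+w)+O(|w|^{\bar p}+|w|^p),
\]
where $\bar p=\min(2,p)>1$. Differentiating the orthogonality conditions gives $|\dot\theta-1|+|\dot y|\lec d_Q(u)$. Since $\LR{Q|\fy}=\LR{\na Q|\psi}=0$, we obtain
\begin{equation}\label{ode}
|\dot\la_\pm\mp\mu\la_\pm|\lec d_Q(u)^{\bar p}.
\end{equation}
We fix a small $\de_0\in(0,1)$, depending only on $d,p$, and take $\e$ small in terms of $\de_0$.

\begin{lem}\label{lem:sign}
There is $C_0$ such that the following holds for $u\in\HH^\e$. If $d_Q(u)\le\de_0$, then $|\la|\lec d_Q(u)\lec\e+|\la_1|$. If $d_Q(u)\ge C_0\e$, then
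\[
|\Theta(u)|\gec\min(d_Q(u),\de_0).
\]
If both conditions hold, then $\sign\Theta(u)=\sign\la_1$.
\end{lem}

\begin{proof}
Let $d_Q(u)\le\de_0$. Expanding $E+M$ at its critical point $Q$ gives
\[
\LR{L_+w_1|w_1}+\LR{L_-w_2|w_2}\le2\e^2+o(\|w\|_{H^1}^2).
\]
By Lemma \ref{lem:coer}, $d_Q(u)\lec\e+|\LR{L_+Z_s|w_1}|$ for every $s\in[0,1]$. If $d_Q(u)\ge C_0\e$ with $C_0$ large, then $\LR{L_+Z_s|w_1}$ has size $d_Q(u)$, and so its sign does not depend on $s$. It remains to note that
\[
\LR{L_+Z_1|w_1}=-\mu\la_1,\qquad\LR{L_+Z_0|w_1}=-\tfrac{p-1}{p+1}\Theta(u)+O(\|w\|_{H^1}^2).
\]
Finally, if $u_n\in\HH^{\e_n}$ with $\e_n\to0$ and $\Theta(u_n)\to0$, then $\limsup\|\na u_n\|_2\le\|\na Q\|_2$. So $u_n$ is optimizing in \eqref{GN} and $d_Q(u_n)\to0$. This gives the lower bound for $d_Q(u)\ge\de_0$.
\end{proof}

From now on we abbreviate $d_Q(t)=d_Q(u(t))$.

\begin{lem}\label{lem:hyp}
If a solution in $\HH^\e$ satisfies $d_Q(t)\le\de_0$ on $[t_1,t_2]$, then on this interval
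\[
d_Q(t)\lec\e+e^{-\mu(t-t_1)/2}d_Q(t_1)+e^{-\mu(t_2-t)/2}d_Q(t_2).
\]
After enlarging $C_0$, the term $\e$ can be omitted whenever $d_Q(t)\ge C_0\e$.
\end{lem}

\begin{proof}
Call the right-hand side $\Phi(t)$. Integrate \eqref{ode} for $\la_-$ from $t_1$ and for $\la_+$ from $t_2$. By Lemma \ref{lem:sign},
\[
d_Q(t)\lec\Phi(t)+\de_0^{\bar p-1}\int_{t_1}^{t_2}e^{-\mu|t-s|}d_Q(s)\,ds.
\]
Since $\int_{t_1}^{t_2}e^{-\mu|t-s|}\Phi(s)\,ds\lec\Phi(t)$ and $\de_0$ is small, $\sup d_Q/\Phi\lec1$.
\end{proof}

\section{The virial estimate and the one-pass theorem}\label{sec:onepass}

\begin{thm}\label{thm:onepass}
There are $0<\e_*\ll R_*\ll\de_0$ with the following property. Let $u$ be a solution in $\HH^{\e_*}$ with $d_Q(0)\le R_*$.
\begin{enumerate}
\item[(i)] If $d_Q(t_*)\ge\de_0$ and $\Theta(u(t_*))>0$ for some $t_*>0$, then $d_Q(t)>R_*$ on $[t_*,T_+)$, and $T_+<\I$.
\item[(ii)] If $d_Q$ first reaches $\de_0$ at a time $t_*>0$ with $\Theta(u(t_*))<0$, then $u$ scatters forward.
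\end{enumerate}
\end{thm}

We write
\[
\rho=|u|^2,\qquad j=2\Im(\bar u\na u),\qquad N=\|\na u\|_2,\qquad c_p=\frac{2(p-1)}{p+1}.
\]
Then $\p_t\rho=-\dv j$. For a vector field $b$ with $b,\p_tb,\na b,\na^2b$ bounded and continuous,
\begin{equation}\label{vir}
\frac d{dt}\int b\cdot j=\int\p_tb\cdot j+4\Re\na b(\na u,\na\bar u)+\na\dv b\cdot\na\rho-c_p|u|^{p+1}\dv b,
\end{equation}
where $\na b(\xi,\zeta)=\sum\p_kb_l\,\xi_k\zeta_l$. For $b=x$ the right-hand side equals $4K(u)$.

If $u=Q+w$, then $\na u-u\na Q/Q=\na w-w\na Q/Q$. Multiply this by $\bar u/|u|$ and take real and imaginary parts. Since $|\na Q|\lec Q$, we get
\begin{equation}\label{gsr}
\big\||u|-Q\big\|_{H^1}+\big\|j/|u|\big\|_2\lec\|w\|_{H^1}.
\end{equation}

The next proposition is the core of the paper. It is proved in Section \ref{sec:mult} and Appendix \ref{app}. Its differential inequalities are meant in integrated form.

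\begin{prop}\label{prop:vir}
Given $M_0,E_0>0$, there are $\alpha\in(0,1]$ and $C$ such that for every $\eta\in(0,1)$ the following holds. There are $C_\eta>0$, $R_\eta\in(0,\eta)$ and a map $u\mapsto b[u]\in L^\I(\R^d;\R^d)$ such that every solution with $M(u)\le M_0$ and $|E(u)|\le E_0$ satisfies $\|b[u]\|_\I\le C_\eta$, and $\A=\int b[u]\cdot j\,dx$ obeys
\begin{align}
\frac{d\A}{dt}&\le\max\big\{4K(u)+\eta(1+N^2),\ -1-N^{3/2}\big\},\label{V1}\\
\frac{d\A}{dt}&\le Cd_Q(u)^\alpha\qquad\text{if }R_\eta\le d_Q(u)\le1,\label{V2}\\
|\A|&\le\eta\qquad\text{if }d_Q(u)\le R_\eta.\label{V3}
\end{align}
\end{prop}

It is essential that $C$ and $\alpha$ do not depend on $\eta$. A solution may spend a very long time near $\cS$, and there the error $\eta$ in \eqref{V1} would accumulate.

\begin{proof}[Proof of Theorem \ref{thm:blow}]
By \eqref{K} and conservation of energy, $-K\ge cN^2-C$. Together with the hypothesis this gives $-K\ge c(1+N^2)$, with a new $c>0$ depending on $u$. For small $\eta$, \eqref{V1} yields
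\[
-\A(t)\ge y(t):=c\int_0^t(1+N^{3/2})\,ds-\A(0).
\]
Also $|\A|\lec C_\eta N$. If $T_+=\I$, then eventually $y>0$ and $\dot y\gec y^{3/2}$, which is impossible.

If $E<0$, then $K\le2E<0$. Now let $M(u)=M(Q)$, $E(u)<E(Q)$ and $K(u(0))<0$. By \eqref{GN}, $\Theta\le0$ implies $K\ge0$, and $\Theta=0$ implies $E(u)\ge E(Q)$. Thus $\Theta>0$ at all times, and $K\le2(E(u)-E(Q))<0$ by \eqref{K}. Negative times are treated by considering $\bar u(-t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:onepass}(i)]
Apply Proposition \ref{prop:vir} with $M_0=M(Q)$ and $E_0=E(Q)+1$. We choose in turn
\[
\de_1\ll\de_0,\qquad\eta\ll\de_1,\qquad R_*\le R_\eta,\qquad\e_*\ll R_*.
\]
Note that $N^2\lec1+|\Theta|$. So \eqref{K}, \eqref{V1} and Lemma \ref{lem:sign} give
\begin{equation}\label{dec}
\frac{d\A}{dt}\le-c\min(d_Q,\de_0)\qquad\text{whenever }\Theta>0\text{ and }d_Q\ge\de_1.
\end{equation}
Let $(t_1,t_2)$ be the component of $\{d_Q>R_\eta\}$ containing $t_*$. Then $t_1\ge0$, and $\Theta>0$ on $(t_1,t_2)$ by Lemma \ref{lem:sign}. Suppose that $t_2<T_+$. By \eqref{V3},
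\begin{equation}\label{ends}
|\A(t_2)-\A(t_1)|\le2\eta.
\end{equation}

Consider those components $I$ of $\{t\in[t_1,t_2]\mid d_Q(t)<\de_0\}$ which meet $\{d_Q\le\de_1\}$. Their number is finite and positive, and outside them $\A$ decreases by \eqref{dec}. For such an $I$, let $[s_1,s_2]$ be the convex hull of $I\cap\{d_Q\le\de_1\}$. By Lemma \ref{lem:hyp} and \eqref{V2},
\[
\A(s_2)-\A(s_1)\le C\de_1^\alpha\int_{s_1}^{s_2}\big(e^{-\mu(t-s_1)/2}+e^{-\mu(s_2-t)/2}\big)^\alpha dt\le C'\de_1^\alpha.
\]
On the rest of $I$ we have \eqref{dec}. At least one endpoint of $I$ has $d_Q=\de_0$. Between this endpoint and $[s_1,s_2]$, the quantity $|\la|$ changes by $\gec\de_0$, while $|\dot\la_\pm|\lec d_Q$. Hence $\int d_Q\,dt\gec\de_0$ there. The total change of $\A$ over $I$ is therefore at most $C'\de_1^\alpha-c\de_0\le-c\de_0/2$. This contradicts \eqref{ends}.

Thus $d_Q>R_\eta$ on $[t_*,T_+)$. By Lemma \ref{lem:sign} and \eqref{K}, $K\le2\e_*^2-cR_\eta<0$ there, and Theorem \ref{thm:blow} gives $T_+<\I$.
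\end{proof}

\section{Scattering after ejection}\label{sec:scat}

\begin{proof}[Proof of Theorem \ref{thm:onepass}(ii)]
Part (i) remains true if we decrease $R_*$ and $\e_*$. Suppose that (ii) fails however small they are. After a time translation we obtain solutions $u_n$ in $\HH^{\e_n}$, $\e_n\to0$, which do not scatter forward and satisfy
\[
d_Q(u_n(-T_n))\to0,\qquad d_Q(u_n(t))\le\de_0\quad(-T_n\le t\le0),
\]
with $d_Q(u_n(0))=\de_0$ and $\Theta(u_n(0))\le-c$. Since $|\dot\la_\pm|\lec\e_n+|\la|$, we have $T_n\to\I$. By Lemma \ref{lem:hyp}, for each $T>0$,
\begin{equation}\label{back}
\limsup_{n\to\I}d_Q(u_n(-T))\lec e^{-\mu T/2}.
\end{equation}
Translate in space so that $y_n(0)=0$. Then $|y_n(-T)|\lec T$. A cutoff at radius $R$ in $\p_t\rho=-\dv j$ shows that the exterior mass changes by $O(T/R)$ on $[-T,0]$. Hence
\[
\limsup_{R\to\I}\limsup_{n\to\I}\|u_n(0)\|_{L^2(|x|>R)}\lec e^{-\mu T/2}
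\]
for every $T$. So a subsequence of $u_n(0)$ converges weakly in $H^1$ and strongly in $L^2\cap L^{p+1}$. Let $U$ be the solution whose data is the limit. Then $M(U)=M(Q)$ and $\Theta(U(0))<0$.

On bounded subsets of $H^1$ the local flow is Lipschitz in $L^2$, see \cite[Section 4.4]{Caz}. Therefore $U$ exists on $(-\I,0]$, and $u_n(t)\rightharpoonup U(t)$ in $H^1$ for each $t\le0$. By \eqref{back}, $d_Q(U(t))\to0$ as $t\to-\I$. It follows that $E(U)=E(Q)\ge\limsup E(u_n)$, and hence $u_n(0)\to U(0)$ strongly in $H^1$.

Now $\|\na U(0)\|_2<\|\na Q\|_2$, and $U$ does not scatter backward. By Theorem \ref{thm:cite}(c) it scatters forward. Since scattering is an open condition, so does $u_n$ for large $n$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We may assume that $C_0\e_*<R_*$. Let $u$ be a solution in $\HH^\e$.

Suppose first that $d_Q>R_*$ on $[0,T_+)$. Then $\Theta$ has a fixed sign and $|\Theta|\gec R_*$. If $\Theta>0$, then $u$ blows up by \eqref{K} and Theorem \ref{thm:blow}. If $\Theta<0$, then $u$ is bounded in $H^1$, and it scatters by Theorem \ref{thm:cite}(b).

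Otherwise $d_Q(t_0)\le R_*$ for some $t_0\ge0$. If $d_Q$ later reaches $\de_0$, then $u$ blows up or scatters by Theorem \ref{thm:onepass}. If it does not, then $u$ is trapped, by Lemma \ref{lem:hyp} with $t_2\to\I$. The three behaviors exclude each other. Applying the same argument to $\bar u(-t)$ gives the nine classes.

Next we discuss openness. Suppose that $u$ blows up forward and $d_Q(t_0)<R_*$ at some time $t_0$. Shortly before $T_+$ we have $d_Q>\de_0$ and $\Theta>0$. These strict inequalities persist for nearby data in $\HH^\e$, which therefore blow up by Theorem \ref{thm:onepass}(i). Along a solution in (3) or (4), $\Theta$ changes sign, so $d_Q<C_0\e<R_*$ at some time. As scattering is an open condition, (1), (3) and (4) are open.

It remains to construct examples. Let $0<r\ll\e$. For $(\la_+,\la_-)\in[-r,r]^2$ take
\[
u(0)=Q+\la_1\fy+i\la_2\psi+\nu Q',
\]
where $\nu=O(r^2)$ is chosen continuously so that $M(u)=M(Q)$. These data lie in $\HH^{Cr}\subset\HH^\e$, and their coordinates in the sense of Section \ref{sec:mod} are $\la_\pm$. As long as $d_Q\le\de_0$, Lemma \ref{lem:sign} and \eqref{ode} give
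\[
|\dot\la_\pm\mp\mu\la_\pm|\le\frac\mu{10}(r+|\la_+|+|\la_-|).
\]
If $|\la_+(0)|=r$, it follows that $|\la_+|$ grows exponentially and $|\la_-|<|\la_+|$ for $t>0$. So $d_Q$ reaches $\de_0$ with $\sign\Theta=\sign\la_1=\sign\la_+(0)$. By Theorem \ref{thm:onepass}, $u$ blows up forward if $\la_+(0)=r$ and scatters forward if $\la_+(0)=-r$. Time reversal exchanges $\la_+$ and $\la_-$, so $\la_-(0)=\pm r$ decides the backward behavior in the same way.

The four corners of the square thus lie in (1)--(4), and the corner $(r,r)$ is an interior point of (2). On each side of the square the behavior in one time direction is fixed. In the other direction, blowup and scattering occur on disjoint, nonempty, relatively open subsets of that side. By connectedness some point of the side is trapped. This gives (5)--(8), while $\cS$ lies in (9).

Finally, the orbit of a solution in (3) is an unbounded set of forward scattering data. Openness and connectedness of the scattering set were shown in Section \ref{sec:ground}. \qed

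\section{Construction of the multiplier for $s_c\ge1/2$}\label{sec:mult}

We prove Proposition \ref{prop:vir} for $1\le\be<2$. In this case $d\ge2$ and $\be<d$. Given $\eta$, we choose $\ka\ll\eta$, then $L$ large in terms of $\ka$, then $\si$ small in terms of $L$, and we put
\[
\tau=e^{-1/\si^2}.
\]
Implicit constants depend only on $d,p,M_0,E_0$, and never on these parameters. The letters $r,s$ denote scales, $d^\times\!r=dr/r$, and a prime stands for $r\p_r$. We suppress the time variable and assume $u\ne0$.

\subsection{Mass at scale $r$}

Let $n=d+10$ and $h(z)=\LR z^{-n}$, where $\LR z=(1+|z|^2)^{1/2}$. This kernel is a superposition of Gaussians, so it is positive definite. With $z=(x-y)/r$, define
\begin{gather*}
m(x,r)=r^{-\be}\int h(z)\rho(y)\,dy,\qquad\tm(x,r)=r^{-\be}\int\LR zh(z)\rho(y)\,dy,\\
B(x,r)=r^{1-\be}\int zh(z)\rho(y)\,dy.
\end{gather*}
The function $\ell=(\log(r^\be m))'\in[0,n]$ is the local dimension of $\rho$. We put
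\[
m^\sharp=m-\ka m'=(1+\ka(\be-\ell))m\simeq m.
\]
The following facts are read off from the kernels:
\begin{gather}
m(y,r)\lec(s/r)^\be m(x,s)\qquad\text{if }s\ge\max(r,|x-y|),\label{m1}\\
|\na^km|+|\na^km^\sharp|+|\na^{k+1}B|\lec r^{-k}m,\qquad|B|\le r\tm,\label{m2}\\
m\le\tm\lec\int_r^\I(r/s)^{n-3}m(x,s)\ds,\label{m3}\\
\na B\le m\,\mathrm{Id},\qquad\dv B=(d-\ell)m=(d-\be)m-m'.\label{m4}
\end{gather}
For \eqref{m4}, note that $\na(zh)=h\,\mathrm{Id}-n\LR z^{-n-2}z\otimes z$. Since $\|u\|_{p+1}^{p+1}\lec1+N^2$, H\"older's inequality gives
\begin{equation}\label{m5}
m\lec\min\big(r^{-\be},(1+N^2)r^\gamma\big),\qquad\gamma:=\frac{d(p-1)}{p+1}-\be.
\end{equation}
Here $\gamma>0$ because $s_c<1$.

\subsection{The weight}

For a function $q$ of the scale, let
\[
Tq(r)=\int_{Lr}^\I\Big(1-\frac{Lr}s\Big)q(s)\ds,\qquad Sq(r)=-(Tq)'(r)=\int_1^\I q(\la Lr)\frac{d\la}{\la^2}.
\]
For each $x$ we define
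\begin{equation}\label{def}
Y=\tau^2+T(m^2),\qquad g=\si L^{-\be}Y^{-1/2},\qquad F=1-T(am^\sharp),\qquad a=gF,
\end{equation}
and the multiplier is
\[
b[u](x)=\int_0^\I a(x,r)B(x,r)\dr.
\]
One should think of $F$ as the part of the bound $\na b\le\mathrm{Id}$ that is still unused at scale $r$. The factor $g$ ensures that only a fraction $O(\si)$ of it is spent per unit of $\log r$. The delay by $L$ makes $a$ vary much more slowly in $x$ than in $r$.

By \eqref{m1} and \eqref{m3},
\begin{equation}\label{Y}
m(s)\lec Y(r)^{1/2}\ \ (s\ge Lr),\qquad S(m^2)\lec Y,\qquad\tm\lec L^\be Y^{1/2},\qquad g\tm\lec\si.
\end{equation}

\begin{lem}\label{lem:a}
The system \eqref{def} has a unique solution with $F$ bounded as $r\to\I$. It is smooth in $x$ and $C^1$ in $t$, and it satisfies
\begin{gather}
0<F\le1,\qquad0\le F'\lec\si F,\qquad0\le a'\lec a,\label{a1}\\
|\na a|\lec\frac{a'}{Lr},\qquad|\na^ka|\lec r^{-k}a\quad(k\le3),\label{a2}\\
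a'(y,r)\lec(s/r)^4a'(x,s)\qquad\text{if }s\ge\max(r,|x-y|).\label{a3}
\end{gather}
Each of $Y,g,F,a$ has comparable values at $(x,r)$ and $(y,r)$ if $|x-y|\le r$.
\end{lem}

\begin{proof}
The equation $F=1-T(gm^\sharp F)$ is linear in $F$, and $gm^\sharp\lec\tau^{-1}r^{-\be}$. For large $r$ it is solved by a Neumann series, which converges together with its derivatives. The value $F(r)$ involves only scales $s\ge Lr$, so the solution extends step by step to all $r>0$.

Suppose that $F>0$ and $F'\le C_1\si F$ at all scales larger than $r$. By \eqref{Y},
\begin{equation}\label{Fp}
0\le\frac{F'(r)}{F(r)}\lec\int_1^\I(gm)(\la Lr)\,(\la L)^{C_1\si}\frac{d\la}{\la^2}\lec\si.
\end{equation}
The constants do not depend on $C_1$ once $C_1\si\log L$ is small. A continuity argument starting from large $r$ proves the bounds on $F$ in \eqref{a1}. The bound on $a'$ then follows from \eqref{Y} and
\begin{equation}\label{ap}
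a'=\frac{a}{2Y}S(m^2)+gS(am^\sharp).
\end{equation}

Let $1\le k\le3$. By \eqref{m2}, $|\na^kY|\lec(Lr)^{-k}S(m^2)$, and so $|\na^kg|\lec r^{-k}g$. Let $H(r)$ be the supremum of $s^k|\na^kF|/F$ over all $x$, all $s\ge r$ and $1\le k\le3$. It is finite for large $r$. Differentiating \eqref{def} gives
\[
|\na^kF(r)|\lec(1+H(Lr))(Lr)^{-k}S(am^\sharp)(r).
\]
Since $S(am^\sharp)=F'\lec\si F$, we get $H(r)\lec\si(1+H(Lr))$. Hence $H\lec\si$. In view of \eqref{ap}, this proves \eqref{a2} and the comparability.

For \eqref{a3}, apply \eqref{m1} at the scales $\la Lr$ and $\la Ls$ inside $S$ in \eqref{ap}. Then use that $a$, $g$ and $a/Y$ increase with the scale, and that $2\be<4$.
\end{proof}

The field $b$ is bounded. Indeed, $|aB|\lec r$ by \eqref{Y}. Moreover $a\le1/\tau$, and $\int_1^\I r^{-\be}|x|h(x/r)\dr\lec1$ because $\be\ge1$. Thus $\|b\|_\I\lec1/\tau$.

Now define the following functions of $x$, with all integrals taken over $(0,\I)$:
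\[
W=\int am\dr,\quad G=\int a'm\dr,\quad\Xi=\int am\ell\dr,\quad\om=1-\int am^\sharp\dr.
\]
Note that $\om=F(x,0+)\ge0$. The function $am$ is integrable and $|(am)'|\lec am$, so it vanishes at both ends. Integration by parts gives $G=-\int am'\dr$. Hence
\begin{equation}\label{id}
W+\ka G+\om=1,\qquad\int a\dv B\dr=(d-\be)W+G=dW-\Xi.
\end{equation}
We call $G$ the gain. Clearly $G+\Xi\lec W\le1$. By \eqref{m3} and \eqref{a3},
\begin{equation}\label{tail}
\int a'\tm\dr\lec G.
\end{equation}

\subsection{Lower bounds for the gain}

Let $\Omega=\{x\mid\sup_rm(x,r)>\si\}$.

\begin{lem}\label{lem:gain}
At every point,
\begin{equation}\label{g1}
\om+G\gec\frac{L^{-\be}}{\si^{-2}+\log(2+N)}.
\end{equation}
On $\Omega$ we have
\begin{equation}\label{g2}
\om\lec\si G,\qquad\Xi\lec\si\log\frac{2+N}\si.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{m1} and the monotonicity of $a$, $S(am^\sharp)\gec L^{-\be}am$. So \eqref{ap} gives
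\begin{equation}\label{g3}
G\gec L^{-\be}\int F(gm)^2\dr\ge L^{-\be}\int(am)^2\dr.
\end{equation}
By \eqref{m5} and $a\le1/\tau$, there is an interval of $d^\times\!r$-length $\lec\si^{-2}+\log(2+N)$ outside of which the integral of $am^\sharp$ is at most $1/4$. If $\om\le1/2$, the integral of $am$ over this interval is $\gec1$. Now \eqref{g1} follows from \eqref{g3} and Cauchy--Schwarz.

For \eqref{g2} we use the versions of $Y$ and $F$ without delay,
\[
Y_0(r)=\tau^2+\int_r^\I m^2\ds\ge Y(r),\qquad F_0(r)=1-\int_r^\I am^\sharp\ds\in[\om,F(r)].
\]
Since $m^2\lec Y_0$, we have $gm\gec\si L^{-\be}m^2/Y_0$. Also $F_0'\gec gmF_0$ and $Y_0'=-m^2$. Therefore $F_0Y_0^{c\si L^{-\be}}$ is nondecreasing in $r$, for some $c>0$.

Let $x\in\Omega$ and pick $r_x$ with $m(x,r_x)>\si$. Then $Y_0(r_x)\gec\si^2$. Define $r_1>r_x$ by $Y_0(r_1)=2\tau^2$. By the choice of $\tau$,
\[
\om\le F_0(r_x)\le F(r_1)(C\tau^2/\si^2)^{c\si L^{-\be}}\le\si^4F(r_1).
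\]
On the other hand, \eqref{g3} gives
\[
G\gec\si^2L^{-3\be}F(r_1)\int_{r_1}^\I\frac{m^2}{Y_0}\dr=\si^2L^{-3\be}F(r_1)\log2.
\]
This proves $\om\lec\si G$. Finally,
\[
\Xi\lec F_0(r_x)+\si\int_{r_x}^\I\ell\dr=F_0(r_x)+\si\log\frac{\|u\|_2^2}{r_x^\be m(x,r_x)},
\]
and $r_x^\gamma\gec\si/(1+N^2)$ by \eqref{m5}.
\end{proof}

\subsection{Maximal estimates}

Let $q=2d/(d+2)\in[1,2)$ and
\[
\MM\phi(x,r)=\sup_{s>r}\Big(\avg_{|y-x|<s}|\phi(y)|^q\Big)^{1/q},\qquad r\ge0.
\]

\begin{lem}\label{lem:max}
For $r\le s$,
\begin{equation}\label{car}
\avg_{|y-x|<s}(g\tm)(y,r)\lec\si(r/s)^{d-\be}.
\end{equation}
Moreover, for $\phi\in L^2$,
\begin{gather}
\iint gm\,(\MM\phi)^2\,dx\dr\lec\si\|\phi\|_2^2,\label{x1}\\
\iint am\,(\MM\phi)^2\,dx\dr\lec\si\int\om|\phi|^2,\qquad\int\om\,\MM\phi(x,0)^2\,dx\lec\int\om|\phi|^2.\label{x2}
\end{gather}
\end{lem}

\begin{proof}
On the ball $|y-x|<s$ we have $g(y,r)\lec g(x,s)$. Also
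\[
\int_{|y-x|<s}\LR{(y-x_1)/r}^{1-n}dy\lec r^d\LR{(x-x_1)/s}^{1-n}
\]
for every $x_1$. So the left side of \eqref{car} is $\lec(r/s)^{d-\be}(g\tm)(x,s)$, and \eqref{Y} proves \eqref{car}.

Thus $gm\,dx\dr$ is a Carleson measure of norm $\lec\si$. We have $\MM\phi(x,r)\lec\MM\phi(y,0)$ for $|y-x|<r$, and $\phi\mapsto\MM\phi(\cdot,0)$ is bounded on $L^2$. Carleson's embedding theorem \cite[Chapter II, \S2]{St} gives \eqref{x1}. The same holds with $q$ replaced by a fixed $q_1\in(q,2)$. Denote the corresponding operator by $\MM_1$.

Fix $x,s$ and let $\Pi(y)=\int_0^s(gm)(y,r)\dr$. Integrating \eqref{Fp} in $r$ gives
\[
\log\frac{F(y,s)}{\om(y)}\le C\Pi(y)+1.
\]
For each $k\ge0$ we have $\Pi\le C\si k+\int_0^{e^{-k}s}gm\dr$. By \eqref{car}, the set $\{\Pi>C\si k+1\}$ has relative measure $\lec e^{-(d-\be)k}$ in the ball $|y-x|<s$. Hence, for small $\si$, any fixed power of $F(x,s)/\om(y)$ has bounded average over this ball. By H\"older's inequality,
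\[
F(x,s)\Big(\avg_{|y-x|<s}|\phi|^q\Big)^{2/q}\lec\Big(\avg_{|y-x|<s}|\om^{1/2}\phi|^{q_1}\Big)^{2/q_1}.
\]
Since $F$ increases with the scale, $F(\MM\phi)^2\lec(\MM_1(\om^{1/2}\phi))^2$ for all $r\ge0$, where $F=\om$ at $r=0$. This implies \eqref{x2}.
\end{proof}

Let $f=|u|$. For almost every $x$ and every $r$,
\[
f(x)\lec\big(r^{\be-d}m(x,r)\big)^{1/2}+r\,\MM(\na f)(x,0).
\]
We optimize in $r$ as in Hedberg \cite{Hed}. Because $d-\be=4/(p-1)$, this gives $f^{p+1}\lec\si^{(p-1)/2}\MM(\na f)(x,0)^2$ outside $\Omega$. Therefore
\begin{equation}\label{hed}
\int_{\Omega^c}f^{p+1}\lec\si^{\frac{p-1}2}N^2,\qquad\int_{\Omega^c}\om f^{p+1}\lec\si^{\frac{p-1}2}\int\om|\na u|^2.
\end{equation}

\subsection{The virial identity}

Let $b_0=\int_{r_0}^\I aB\dr$ with $r_0>0$. Then \eqref{vir} applies to $b_0$, and $\|b-b_0\|_\I\lec r_0$. All the bounds below are uniform in $r_0$.

Put $v=j/\rho$ where $\rho>0$, and $v=0$ elsewhere. Almost everywhere, $4\Re\na u\otimes\na\bar u=4\na f\otimes\na f+\rho v\otimes v$. With $D_t=\p_t+v(x)\cdot\na_x$, the identity \eqref{vir} becomes
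\begin{equation}\label{split}
\frac d{dt}\int b_0\cdot j=\cC+\int_{r_0}^\I\cQ_r\dr+\int4\na b_0(\na f,\na f)-c_pf^{p+1}\dv b_0,
\end{equation}
where
\[
\cC=\int\rho\,v\cdot D_tb_0\,dx,\qquad\cQ_r=\int\na\dv(aB)\cdot\na\rho\,dx.
\]
By \eqref{m2}, \eqref{a2} and \eqref{tail}, $\int|\na a||B|\dr\lec G/L$. So \eqref{m4} gives
\begin{equation}\label{hess}
\na b_0(\xi,\xi)\le\Big(W+\frac{CG}L\Big)|\xi|^2,\qquad\dv b_0=\int_{r_0}^\I a\dv B\dr+O\Big(\frac GL\Big),
\end{equation}
and $|\na b_0|\lec1$.

The next lemma controls the time dependence of the multiplier. This is where the condition $\be<2$ is used to make the error small.

\begin{lem}\label{lem:C}
We have $\cC\le\int(W+CL^{\be-2}G)\rho|v|^2\,dx$.
\end{lem}

\begin{proof}
Let $z=(x-y)/r$. The continuity equation gives
\[
D_tB=r^{-\be}\int\big[h(z)\,\mathrm{Id}-n\LR z^{-n-2}z\otimes z\big](v(x)-v(y))\rho(y)\,dy.
\]
Define $Z(x,r)\ge0$ by
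\[
mZ^2=r^{-\be}\int\LR z^{-n-2}|z\cdot(v(x)-v(y))|^2\rho(y)\,dy.
\]
The kernels of $m$ and $m^\sharp$ are linear combinations of $\LR z^{-n}$ and $\LR z^{-n-2}$. The continuity equation and Cauchy--Schwarz therefore give
\begin{equation}\label{Z}
r|D_tm|+r|D_tm^\sharp|\lec mZ.
\end{equation}

\emph{Step 1: the term $aD_tB$.} Fix $r$ and abbreviate
\[
d\pi=r^{-\be}\rho(x)\rho(y)\,dx\,dy,\quad\xi=z\cdot v(x),\quad\zeta=z\cdot v(y),\quad\chi=\sqrt{a(x)}-\sqrt{a(y)}.
\]
Then
\begin{multline*}
\int\rho\,a\,v\cdot D_tB=\int am\rho|v|^2-\iint a(x)h(z)\,v(x)\cdot v(y)\,d\pi\\
-n\iint\LR z^{-n-2}a(x)\xi(\xi-\zeta)\,d\pi.
\end{multline*}
We symmetrize the double integrals in $x$ and $y$. In the first one, $a(x)$ becomes $\sqrt{a(x)a(y)}+\chi^2/2$. The part containing $\sqrt{a(x)a(y)}$ is nonnegative, because $h$ is positive definite. In the second one, $a(x)\xi(\xi-\zeta)$ becomes
\[
\tfrac12(\xi-\zeta)(a(x)\xi-a(y)\zeta)\ge\tfrac18(a(x)+a(y))(\xi-\zeta)^2-\tfrac14\chi^2(\xi+\zeta)^2.
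\]
As $n\ge4$, we obtain
\begin{equation}\label{step1}
\int\rho\,a\,v\cdot D_tB\le\int am(|v|^2-Z^2)\rho+C\iint h(z)\chi^2|v(x)|^2\,d\pi.
\end{equation}
By \eqref{a1} and \eqref{a2}, $|\na\sqrt a|^2\lec a'/(Lr)^2$. Applying \eqref{a3} along the segment from $x$ to $y$, we find $\chi^2\lec L^{-2}\LR z^6a'(x,s)$ for $r\LR z\le s\le2r\LR z$. Averaging over these $s$ gives
\[
r^{-\be}h(z)\chi^2\lec L^{-2}\int_r^\I(r/s)^{n-8}s^{-\be}h\Big(\frac{x-y}s\Big)a'(x,s)\ds.
\]
So the last term in \eqref{step1}, integrated in $r$, is $\lec L^{-2}\int G\rho|v|^2$.

\emph{Step 2: the term $(D_ta)B$.} Its contribution to $\cC$ is at most $\int\rho|v|\,J\,dx$, where
\[
J(x)=\int_{r_0}^\I r|D_ta|\,\tm\dr.
\]
This integral is finite, since $D_ta=O(r^{-1-\be})$ as $r\to\I$. Differentiating \eqref{def} and using \eqref{Z}, we get
\[
r|D_ta(r)|\lec\int_{Lr}^\I\frac rs\Big[\frac{a(r)}{Y(r)}(m^2Z)(s)+g(r)(amZ)(s)+g(r)\,s|D_ta(s)|\,m(s)\Big]\ds.
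\]
Multiply by $\tm(r)$ and integrate over $r>r_0$. Since $g\tm\lec\si$, the last term contributes $\lec\si J/L$ and can be absorbed. Thus $J\lec\int_{r_0}^\I\Gamma Z\ds$, where
\[
\Gamma(s)=\int_0^{s/L}\frac rs\,\tm(r)\Big[\frac{a(r)}{Y(r)}m(s)^2+g(r)(am)(s)\Big]\dr.
\]
We estimate $\Gamma$ in two ways. By \eqref{ap} and \eqref{tail},
\[
\int\Gamma\ds\lec\frac1L\int a'\tm\dr\lec\frac GL.
\]
For $r\le s/L$, \eqref{Y} gives $\tm(r)m(s)\lec L^\be Y(r)$, and also $a(r)\le a(s)$. Hence
\[
\Gamma(s)\lec L^{\be-1}(am)(s).
\]
By Cauchy--Schwarz, $J^2\lec L^{\be-2}G\int_{r_0}^\I amZ^2\dr$. Consequently
\[
|v|J\le\int_{r_0}^\I amZ^2\dr+CL^{\be-2}G|v|^2.
\]
The first term on the right is cancelled by the negative term in \eqref{step1}.
\end{proof}

\begin{lem}\label{lem:Q}
For every $r>0$, $|\cQ_r|\lec\int am\,(\MM\na f)^2\,dx$.
\end{lem}

\begin{proof}
Fix $x_0$. Let $\bar f$ be the average of $f$ over the ball $|x-x_0|<r$, and put
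\[
P(x_0)=\int\LR z^{1-n}|\rho(y)-\bar f^2|\,dy,\qquad z=(x_0-y)/r.
\]
We use Cauchy--Schwarz, and then the Sobolev--Poincar\'e inequality $W^{1,q}\subset L^2$ on the balls of radius $2^kr$. This gives
\[
P^2\le\int\LR z^{2-n}|f-\bar f|^2\int h(z)(f+\bar f)^2\lec r^{d+2}(\MM\na f)^2\,r^\be m,
\]
where the right side is evaluated at $(x_0,r)$. The kernel of $B$ is odd, so we may replace $\rho$ by $\rho-\bar f^2$ in its definition. With \eqref{a2} we get
\[
|\na^k\dv(aB)(x)|\lec a(x_0,r)r^{-k-\be}P(x_0)\qquad(|x-x_0|<r,\ k=1,2).
\]
Let $\phi$ be smooth, supported in the unit ball, with $\int\phi=1$. Then
\[
\cQ_r=-r^{-d}\iint\dv_x\Big[\phi\Big(\frac{x-x_0}r\Big)\na\dv(aB)\Big](\rho(x)-\bar f^2)\,dx\,dx_0.
\]
Hence $|\cQ_r|\lec r^{-d-2-\be}\int aP^2\,dx_0$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:vir} for $s_c\ge1/2$}

Insert \eqref{hess}, Lemmas \ref{lem:C} and \ref{lem:Q}, and \eqref{x2} into \eqref{split}. Integrate in time and let $r_0\to0$ by dominated convergence. Since $L^{\be-2}\ll\ka$, the identities \eqref{id} give
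\begin{equation}\label{master}
\frac{d\A}{dt}\le\int(4-2\om-2\ka G)|\na u|^2-c_p\int\Big((d-\be)W+G-\frac{CG}L\Big)f^{p+1}.
\end{equation}

\emph{The case $N\ge\si^{-10}$.} By \eqref{id}, the last bracket in \eqref{master} is at least $(d-\be)(1-\om)+G/2$. On $\Omega$ this is at least $d-\be$, by \eqref{g2}. On $\Omega^c$ we control the term containing $\om$ by \eqref{hed}. Since $c_p(d-\be)=8/(p+1)$, we obtain
\[
\frac{d\A}{dt}\le8E(u)-\int(\om+2\ka G)|\na u|^2\le8E_0-\frac{c\ka L^{-\be}N^2}{\si^{-2}+\log(2+N)},
\]
where we used \eqref{g1}. For small $\si$ and $N\ge\si^{-10}$, the right side is at most $-1-N^{3/2}$.

\emph{The case $N\le\si^{-10}$.} By \eqref{id}, the same bracket is at least $d-C(\om+\ka+\Xi)$. We use \eqref{g2} on $\Omega$ and \eqref{hed} on $\Omega^c$. This yields
\[
\frac{d\A}{dt}\le4K(u)+C\big(\ka+\si\log(1/\si)+\si^{(p-1)/2}\big)(1+N^2).
\]
The two cases together prove \eqref{V1}.

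\emph{Estimates near $\cS$.} The construction commutes with translations and phase rotations. So let $u=Q+w$ with $\de:=\|w\|_{H^1}=d_Q(u)\le1$. By \eqref{gsr}, $|\A|\lec\de/\tau$. This gives \eqref{V3} for small $R_\eta$.

By Lemma \ref{lem:C} and \eqref{gsr}, $\cC\le C\de^2$. Since $e^{it}Q$ is a solution with $j=0$, \eqref{vir} shows that
\[
\int4\na b_0(\na Q,\na Q)+\na\dv b_0\cdot\na(Q^2)-c_pQ^{p+1}\dv b_0=0,
\]
where $b_0$ is still the field built from $u$. Subtract this from \eqref{split}. The terms containing $\na b_0$ and $\dv b_0$ leave $O(\de)$, by \eqref{gsr} and $|\na b_0|\lec1$. It remains to bound the integral in $r$ of
\[
\cQ_r-\cQ_r^0,\qquad\cQ_r^0:=\int\na\dv(aB)\cdot\na(Q^2)\,dx.
\]
Let $r_1=\de^{1/4}$. We have $|\Delta\dv(aB)|\lec r^{-2}$ and $\|\rho-Q^2\|_1\lec\de$. So the scales $r>r_1$ contribute $O(\de r_1^{-2})$.

For $r\le r_1$ we use \eqref{car} with $s=1$. Since $|\dv(aB)|\lec g\tm$, it gives $|\cQ_r^0|\lec r^{d-\be}$. Also $(\MM\na Q)^2\lec\LR x^{-d-2}$, so Lemma \ref{lem:Q} gives
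\[
|\cQ_r|\lec r^{d-\be}+\int gm\,\big(\MM\na(f-Q)\big)^2dx.
\]
By \eqref{x1} and \eqref{gsr}, these scales contribute $O(r_1^{d-\be}+\de^2)$. This proves \eqref{V2} with $\alpha=\min(1/2,(d-\be)/4)$ and a constant independent of $\eta$. \qed

\appendix

\section{The multiplier for $s_c<1/2$}\label{app}

Here $(d-1)(p-1)<4$. The multiplier and the proof of \eqref{V1} are due to Yang \cite{Y} and Liu, Yang \cite{LY}. We recall them because we also need \eqref{V2} and the case $d=1$. In this appendix a prime denotes $d/dz$.

Fix a coordinate $z=x_k$. Let $m(z)$ and $\bar\jmath(z)$ be the integrals of $\rho$ and $j_k$ over the other variables. Put $g=\sqrt m$ and $\Pi(z)=\int_{-\I}^zm$. Then $|g'(z)|\le\|\p_ku(z,\cdot)\|_2$. Moreover $\bar\jmath$ is continuous in time with values in $L^1\cap L^2$, and $\p_t\Pi=-\bar\jmath$.

For $\tau>0$ let $H=z^2/2-\tau^{-1}\int_0^z\Pi$. Let $\widehat H$ be its convex envelope, and set $b_\tau=z-\widehat H'$. By Taylor's formula the contact set $\{\widehat H=H\}$ equals $\{m_*\le\tau\}$, where
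\[
m_*=\sup_{r\ne0}m_r\ge m,\qquad m_r(z)=2\int_0^1(1-s)m(z+rs)\,ds.
\]
The complement of the contact set is open and bounded, and $b_\tau'=1$ there. On the contact set $b_\tau=\Pi/\tau$. Hence $0\le b_\tau'\le1$ and $0\le b_\tau\le\|u\|_2^2/\tau$.

On any large interval, $\widehat H'$ is the $L^2$ projection of $H'$ onto the cone of nondecreasing functions. Projections onto convex sets are monotone, so for any two times
\[
\tau\|b_\tau(t)-b_\tau(s)\|_2^2\le\LR{b_\tau(t)-b_\tau(s)\,|\,\Pi(t)-\Pi(s)}.
\]
Thus $b_\tau$ is locally Lipschitz in time in the $L^2$ metric, and $\int\p_tb_\tau\,\bar\jmath\le0$ almost everywhere.

Let $\Lambda\ge1$, $\tau_0\in(0,1)$ and $\tau_1=e^{-\Lambda}\tau_0$. Define $b_k=\Lambda^{-1}\int_{\tau_1}^{\tau_0}b_\tau\,d\tau/\tau$. With $\vartheta=\min(\tau_0,\max(m_*,\tau_1))$,
\[
\Lambda b_k'=\log(\vartheta/\tau_1)+m(\vartheta^{-1}-\tau_0^{-1}).
\]
In particular $b_k'=1$ where $m\ge\tau_0$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Then
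\[
|m_r'(z)|=\Big|\frac2r\int_0^1\big(g(z+rs)^2-g(z)^2\big)\,ds\Big|\lec m_*(z)^{1/2}\,\mathcal M(g')(z).
\]
So $m_*$ is locally absolutely continuous, and its derivative obeys the same bound. It follows that $b_k''\in L^2$ and
\[
|b_k''m'|\lec\Lambda^{-1}|g'|\,\mathcal M(g')\,\mathbf 1_{\{m<\tau_0\}}.
\]

Take $b[u]=(b_1(x_1),\dots,b_d(x_d))$. At a fixed time this field is regular enough for \eqref{vir}, by approximation. The function $\A$ is locally Lipschitz, and the term containing $\p_tb$ is nonpositive. The Gagliardo--Nirenberg inequality on the slices $\{x_k=z\}$ gives
\[
\int_{\{m<\tau_0\}}|u|^{p+1}\lec\tau_0^{(p-1)/2}\|u\|_{H^1}^2,
\]
because $(d-1)(p-1)\le4$. For $d=1$ this bound is trivial. Therefore
\[
\frac{d\A}{dt}\le4K(u)+C\tau_0^{(p-1)/2}(1+N^2)+\frac{CN}\Lambda\sum_k\|g'\|_{L^2(m<\tau_0)}.
\]
This gives \eqref{V1} for large $\Lambda$ and small $\tau_0$.

Now let $u=Q+w$ with $\de=\|w\|_{H^1}=d_Q(u)\le1$, and let $g_Q(z)=\|Q(z,\cdot)\|_2$. Then $|g'|\lec g_Q+\|\p_kw(z,\cdot)\|_2$. On $\{m<\tau_0\}$ we have $g_Q\le\tau_0^{1/2}+\|w(z,\cdot)\|_2$. Since $g_Q\in L^1\cap L^2$, it follows that
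\[
\|g'\|_{L^2(m<\tau_0)}\lec\tau_0^{1/4}+\de^{1/2}.
\]
Also $|K(u)|\lec\de$. Hence
\[
\frac{d\A}{dt}\le C\big(\de^{1/2}+\tau_0^{1/4}+\tau_0^{(p-1)/2}\big),\qquad|\A|\lec e^\Lambda\de/\tau_0.
\]
Choose $\tau_0\ll\eta e^{-\Lambda}$ and $R_\eta=\tau_0^3$. Then \eqref{V3} holds, and so does \eqref{V2} with $\alpha=\min(1/12,(p-1)/6)$. \qed

\section{Table of notation}

\begin{center}\small
\begin{tabular}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$M,E,K$; $\be$ & mass, energy, virial functional; $2s_c$ & Section 1\\
$\cS$, $d_Q$, $\HH^\e$ & ground states, distance, energy region & Section 1\\
$\Theta$; $\mu,\fy,\psi$ & excess potential energy; unstable mode & Section \ref{sec:ground}\\
$\la_\pm$, $\de_0$ & hyperbolic coordinates, exit radius & Section \ref{sec:mod}\\
$\rho,j,N,\A$ & density, current, $\|\na u\|_2$, adapted virial & Section \ref{sec:onepass}\\
$m,B$; $a,g,F$ & mass and field at scale $r$; weights & Section \ref{sec:mult}\\
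$W,G,\om$ & total weight, gain, unused part & \eqref{id}\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{AIKN} T. Akahori, S. Ibrahim, H. Kikuchi, H. Nawa, \emph{Global dynamics above the ground state energy for the combined power-type nonlinear Schr\"odinger equations with energy-critical growth at low frequencies}, Mem. Amer. Math. Soc. 272 (2021).

\bibitem{AN} T. Akahori, H. Nawa, \emph{Blowup and scattering problems for the nonlinear Schr\"odinger equations}, Kyoto J. Math. 53 (2013).

\bibitem{Bec} M. Beceanu, \emph{A critical center-stable manifold for Schr\"odinger's equation in three dimensions}, Comm. Pure Appl. Math. 65 (2012); arXiv:0909.1180.

\bibitem{CFR} L. Campos, L. G. Farah, S. Roudenko, \emph{Threshold solutions for the nonlinear Schr\"odinger equation}, Rev. Mat. Iberoam. 38 (2022); arXiv:2010.14434.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

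\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{DWZ} D. Du, Y. Wu, K. Zhang, \emph{On blow-up criterion for the nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst. 36 (2016).

\bibitem{DHR} T. Duyckaerts, J. Holmer, S. Roudenko, \emph{Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation}, Math. Res. Lett. 15 (2008).

\bibitem{DR1} T. Duyckaerts, S. Roudenko, \emph{Threshold solutions for the focusing 3D cubic Schr\"odinger equation}, Rev. Mat. Iberoam. 26 (2010).

\bibitem{DR2} T. Duyckaerts, S. Roudenko, \emph{Going beyond the threshold: scattering and blow-up in the focusing NLS equation}, Comm. Math. Phys. 334 (2015); arXiv:1409.4821.

\bibitem{FXC} D. Fang, J. Xie, T. Cazenave, \emph{Scattering for the focusing energy-subcritical nonlinear Schr\"odinger equation}, Sci. China Math. 54 (2011); arXiv:1101.3058.

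\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).

\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).

\bibitem{HR1} J. Holmer, S. Roudenko, \emph{A sharp condition for scattering of the radial 3D cubic nonlinear Schr\"odinger equation}, Comm. Math. Phys. 282 (2008).

\bibitem{HR2} J. Holmer, S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation}, Comm. Partial Differential Equations 35 (2010).

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, I and II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

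\bibitem{LY} B. Liu, B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.

\bibitem{NR} K. Nakanishi, T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data}, Commun. Pure Appl. Anal. 15 (2016).

\bibitem{NS} K. Nakanishi, W. Schlag, \emph{Global dynamics above the ground state energy for the cubic NLS equation in 3D}, Calc. Var. Partial Differential Equations 44 (2012); arXiv:1007.4025.

\bibitem{NS2} K. Nakanishi, W. Schlag, \emph{Global dynamics above the ground state for the nonlinear Klein--Gordon equation without a radial assumption}, Arch. Ration. Mech. Anal. 203 (2012).

\bibitem{OT} T. Ogawa, Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991).

\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

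\bibitem{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\bibitem{W1} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\bibitem{W2} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\bibitem{Y} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.

\end{thebibliography}

\end{document}
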